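\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}

\title{On canonical algebras of smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koll\'ar conjectured that the total space of a one--parameter smoothing of a rational surface singularity has a finitely generated canonical algebra. We construct smoothings by capping off the pages of a planar open book holomorphically and then moving the caps. In this way we disprove the conjecture in every multiplicity at least five, and we find smoothing components which come from no P--modification.
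\end{abstract}

\section{Introduction}

The deformation space of a rational surface singularity can have many components. For quotient singularities they were explained by Koll\'ar and Shepherd-Barron \cite{KSB}: each component is obtained by blowing down the $\mathbb Q$--Gorenstein deformations of a partial resolution with ample canonical class. One finds this partial resolution as the central fibre of the canonical model of a smoothing. In 1991 Koll\'ar proposed the same picture for all rational singularities, with partial resolutions replaced by the more general \emph{P--modifications}. The proposal rests on the following conjecture \cite[6.2.1]{Kol}, see also \cite[Chapter~14]{Stbook}: \emph{if $\cX$ is the total space of a one--parameter smoothing of a rational surface singularity, then the canonical algebra}
\[
\bigoplus_{n\geq 0}\cO_{\cX}(nK_{\cX})
\]
\emph{is a finitely generated $\cO_{\cX}$--algebra.} This is true for quotient singularities. It is also true in multiplicity at most three, where every deformation has a simultaneous resolution after a base change. The predicted description of the components was confirmed by Stevens for rational quadruple points \cite{St}, by Park and Shin for various sandwiched singularities \cite{PS}, and by Jeon and Shin for weighted homogeneous singularities with a sufficiently negative central curve \cite{JS}. To our knowledge the general case has remained open.

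We show that the conjecture is false, and that it fails already in multiplicity five. One counterexample is a smoothing of the surface in $\C^6$ on which the matrix
\begin{equation}\label{e:matrix}
\begin{pmatrix}
y_1&y_2&y_3&y_4&y_5\\
y_1+x^8&2y_2+x^7&3y_3+x^6&4y_4+x^6&5y_5+x^6
\end{pmatrix}
\end{equation}
has rank at most one. In fact, the existence of a bad smoothing is forced by the topology. Take a star--shaped graph with a central $(-m)$--vertex and $m\geq5$ sufficiently long legs of $(-2)$--vertices. Then \emph{every} singularity with this resolution graph is rational of multiplicity $m$ and has a smoothing whose canonical algebra is not finitely generated (Theorem~\ref{t:main}). Consequently each of these singularities has a smoothing component which comes from no P--modification (Corollary~\ref{c:comp}).

Our singularities have reduced fundamental cycle, and our construction shares a capping step with the method Gay and Stipsicz \cite{GS} used for this class to rule out rational homology disk smoothings. They cap off the binding of a planar open book by symplectic $2$--handles. This closes up a Milnor fibre to a rational surface, where an obstruction can be read off from the position of the cap. We attach the handles holomorphically and in families. The canonical class and the cap then determine a nef class on the rational surface, and our obstruction is that this class restricts to a line bundle of infinite order on a cycle of two rational curves. The use of such bundles to obstruct finite generation goes back to Zariski \cite{Zar}. It was carried over to divisorial algebras of singularities by Cutkosky \cite{Cut}, and Koll\'ar \cite{Kol2} used gluing along double curves to a similar end. What is new here is that the phenomenon can be forced on the \emph{canonical} class of a smoothing of a \emph{rational} singularity.

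Section~\ref{s:two} contains the handle attachment and explains how a family of caps gives a smoothing. In Section~\ref{s:three} we write down the families we need and compute their pluricanonical forms. Finite generation is disproved in Section~\ref{s:four}. The ground field is $\C$.

\section{Holomorphic handle attachments}\label{s:two}

Fix integers $m\geq3$ and $b_1,\dots,b_m\geq2$, and let $\Gamma(b_1,\dots,b_m)$ be the plumbing tree of spheres in Figure~\ref{f:star}. Let $(X,0)$ be a normal surface singularity whose minimal resolution $\widetilde X$ has this graph, and let $Z$ be the sum of the exceptional curves. Then $Z$ has degree $-1$ on the last curve of each leg and degree $0$ on all other curves. So $Z$ is the fundamental cycle, and it has arithmetic genus zero. By Artin \cite{Art}, the singularity is rational of multiplicity $-Z^2=m$, and its maximal ideal generates $\cO_{\widetilde X}(-Z)$.

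\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9]
\fill (0,0) circle (2pt) node[left] {$-m$};
\foreach \y in {0.9,-0.9}{
 \draw (0,0)--(1.5,\y)--(3.3,\y);
 \draw (4.3,\y)--(4.9,\y);
 \node at (3.8,\y) {$\cdots$};
 \foreach \x in {1.5,2.7,4.9}{\fill (\x,\y) circle (2pt) node[above] {$-2$};}
}
\node at (3.2,0.2) {$\vdots$};
\node[right] at (5.4,0.9) {($b_1-1$ vertices)};
\node[right] at (5.4,-0.9) {($b_m-1$ vertices)};
\end{tikzpicture}
\caption{The graph $\Gamma(b_1,\dots,b_m)$. It has $m$ legs.}
\label{f:star}
\end{figure}

For polynomials $c_1,\dots,c_m\in\C[x]$ with pairwise distinct values at $0$, put
\[
\eta_i=\frac{x^{b_i}}{v-c_i(x)},\qquad R=\C[x]_{(x)}[\eta_1,\dots,\eta_m]\subset\C(x,v).
\]

\begin{thm}\label{t:cap}
The polynomials $c_i$ can be chosen so that $(X,0)$ is the analytic germ of $\Spec R$ at the point $x=\eta_1=\dots=\eta_m=0$.
\end{thm}

\begin{proof}
A general function $x$ in the maximal ideal has divisor $Z+D_1+\dots+D_m$ on $\widetilde X$, where $D_i$ is a disk transverse to the last curve of the $i$th leg. The boundaries of these disks form the binding of the planar open book $\arg x$.

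Near $D_i\cap Z$ choose coordinates $(x',y)$ with $x=x'y$ and $D_i=\{x'=0\}$. Along a small circle $|y|=\epsilon$ in $D_i$, the functions $(x,y)$ are coordinates as well. Let $\Delta=\{|x|<\delta\}$, with $\delta$ much smaller than $\epsilon$. Cut off $x^{-1}(\Delta)$ along the $m$ hypersurfaces $|y|=\epsilon$, and along each of them use the coordinates $(x,y)$ to glue in the $2$--handle
\[
\Delta\times\{y\in\PP^1 : |y|\geq\epsilon\}.
\]
We get a smooth complex surface $V$ with a proper map $x\colon V\to\Delta$. The cocores $\Delta\times\{\infty\}$ are disjoint sections.

The central fibre is reduced, and consists of $Z$ and of $m$ spheres extending the $D_i$. Each of these spheres meets the rest of the fibre once, so it has square $-1$. Blow them down, and then blow down the legs one curve at a time. The central fibre becomes a smooth rational curve, so after shrinking $\Delta$ the surface becomes $\Delta\times\PP^1$. In a suitable coordinate $v$ on $\PP^1$, the sections are graphs $v=c_i(x)$ with distinct finite values $c_i(0)$. We recover $V$ by blowing up, $b_i$ times in succession, the point where the $i$th section meets the central fibre. These blow--ups depend only on $c_i$ modulo $x^{b_i}$. We may therefore take the $c_i$ to be polynomials and regard $V$ as a scheme over $\C[x]_{(x)}$.

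Let $V^\circ$ be the complement of the sections. The function $\eta_i$ is a morphism $V\to\PP^1$ which vanishes on $Z$, and its polar divisor is the $i$th section. If a regular function on $V^\circ$ has a pole of order $k$ along that section, we can lower the order by subtracting a $\C[x]_{(x)}$--multiple of $\eta_i^k$. Hence $R$ is the ring of all regular functions on $V^\circ$, and in particular it is normal. The birational map $V^\circ\to\Spec R$ is proper, because $V^\circ$ is the locus where all the $\eta_i$ are finite. It contracts exactly the complete curves of $V^\circ$, which are the components of $Z$.
\end{proof}

The last paragraph also shows that every choice of the $c_i$ gives a singularity with graph $\Gamma(b_1,\dots,b_m)$. The surface \eqref{e:matrix} is the case $c_i=i$ of $\Gamma(8,7,6,6,6)$, with $y_i=\eta_i$ and with $v$ the ratio of the two rows.

Next we let the sections move with a parameter $t$. Put $O=\C[x,t]_{(x,t)}$ and $B=\Spec O$. Let $\widetilde B$ be the blow--up of the closed point $0\in B$, with exceptional curve $e$. Suppose that $\pi\colon T\to\widetilde B$ is obtained from a $\PP^1$--bundle by successively blowing up smooth curves, and that $\cC_1,\dots,\cC_m$ are disjoint sections of $\pi$. Write
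\[
S=\pi^*e,\qquad \cC=\cC_1+\dots+\cC_m,\qquad C_i=\cC_i\cap S,\qquad T^*=T\setminus(S\cup\cC).
\]

\begin{thm}\label{t:family}
Assume that
\begin{enumerate}
\item $\cC$ is $\pi$--ample;
\item $\cC_i\cdot C_i=-b_i$ for each $i$;
\item over the strict transform of $\{t=0\}$ the family $T$ is a product with $\PP^1$, in which $\cC_i$ is the graph $v=c_i(x)$.
\end{enumerate}
Then the ring $A$ of regular functions on $T^*$ is generated over $O$ by functions $y_1,\dots,y_m$ vanishing along $S$. The threefold $\cX=\Spec A$ is normal, and it contains $T^*$ as an open set whose complement has codimension two. At the point $\fm=(x,t,y_1,\dots,y_m)$, the function $t$ defines a smoothing of the singularity of $\Spec R$.
\end{thm}

\begin{proof}
By (2), the restriction of $\cO_T(\cC_i-b_iS)$ to $\cC_i\cong\widetilde B$ has degree zero on $e$, so it is trivial. Moreover
\[
H^1(T,\cO_T(-b_iS))=H^1(\widetilde B,\cO_{\widetilde B}(-b_ie))=0.
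\]
Thus $\cO_T(\cC_i-b_iS)$ has a section $y_i$ with no zero on $\cC_i$. We view it as a function with a simple pole along $\cC_i$.

If $f\in A$ has a pole of order $k\geq1$ along $\cC_i$, then $f/y_i^k$ restricts to a regular function on $\cC_i\setminus S\cong B\setminus\{0\}$, that is, to an element of $O$. Subtracting the corresponding multiple of $y_i^k$ lowers the order of this pole and does not affect the poles along the other sections. A function in $A$ without poles along $\cC$ lies in $O$. So $A$ is spanned over $O$ by $1$ and the powers $y_i^k$.

The ring $A$ is normal since $T^*$ is smooth. By (1) the morphism $T^*\to B\setminus\{0\}$ is affine, so $T^*$ is the part of $\cX$ over $B\setminus\{0\}$.

Now restrict to the surface in (3). There $y_i$ becomes $u_i\eta_i+x^{b_i}u_i'$, with $u_i,u_i'\in O/tO$ and $u_i$ a unit. Comparing poles, we see that the restrictions of $1$ and of the $y_i^k$ are linearly independent over $O/tO$. Hence restriction has kernel $tA$, and it induces an isomorphism $A/tA\cong R$. In particular $t,x$ is a regular sequence, so $\cX\setminus T^*$ has codimension two. Finally, $t$ is flat because $A$ is a domain. Since $\cX$ is smooth where $t\neq0$, generic smoothness shows that the nearby fibres of the analytic germ are smooth.
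\end{proof}

\begin{rem}
The handles in Theorem~\ref{t:cap} are attached with the page framing. In \cite{GS} this framing is used for all binding components but one; we use it for all of them, as in \cite{Eli}. The surface $S$ then contains the whole cap, namely a fibre of $S\to e$ together with the spheres $C_i$ of square $-b_i$. Both theorems of this section have close relatives in singularity theory: see Spivakovsky \cite{Spi} for the first, and the constructions of Pinkham \cite{Pin}, de Jong--van Straten \cite{dJvS} and N\'emethi--Popescu-Pampu \cite{NP} for the second. We gave direct proofs because we need the model $T$ itself.
\end{rem}

\section{Examples: a nodal cubic, a conic and lines}\label{s:three}

From now on $m\geq5$. Put $z_1=2$, $z_2=1$ and $z_i=0$ for $i\geq3$, and let
\[
\beta_i=m+1+(m-4)z_i.
\]
Thus $(\beta_1,\dots,\beta_m)=(3m-7,\,2m-3,\,m+1,\dots,m+1)$. We assume that $b_i\geq\beta_i$ for all $i$. Let $X$ be any singularity with graph $\Gamma(b_1,\dots,b_m)$, and let $c_1,\dots,c_m$ be given by Theorem~\ref{t:cap}.

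Let $w$ be a coordinate on $\PP^1$. Extend $(B\setminus\{0\})\times\PP^1$ to a $\PP^1$--bundle $Y\to\widetilde B$ as follows. Over the chart with coordinates $x$ and $\tau=t/x$, use the fibre coordinate $v=w/x$. Over the chart with coordinates $t$ and $\xi=x/t$, use $\bar w=w/t$. The part of $Y$ over $e$ is the surface $\FF_1$, the blow--up of the plane with coordinates $[x:t:w]$ at $o=[0:0:1]$. The section $\cG=\{w=\infty\}$ meets $\FF_1$ in the exceptional curve $G$. We write $F$ for a general fibre of $\FF_1\to e$. Since $Y$ is proper over the local scheme $B$, all its closed points lie on $\FF_1$. So disjointness, transversality and relative ampleness can be checked over $e$, and the same is true for blow--ups of $Y$.

Define
\[
\alpha_1=x^2-t^2,\quad h_1=\frac{t^3}{\alpha_1},\qquad
\alpha_2=x-3t,\quad h_2=\frac{t^2}{\alpha_2},\qquad
\alpha_i=1,\quad h_i=0\quad(i\geq3).
\]
For constants $\gamma_i$, consider the polynomials
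\[
\ell_i=\alpha_i\cdot\bigl(w-xc_i(x)-\gamma_it-h_i\bigr).
\]
Divide $\ell_i$ by $x^{z_i+1}$ in the first chart and by $t^{z_i+1}$ in the second. The result is linear in the fibre coordinate, and its two coefficients have no common zero. Hence it defines a section $\overline{\cC}_i$ of $Y$. Over $\tau=0$ this section is $v=c_i(x)$. It meets $\FF_1$ in the graph $\overline C_i$ of
\[
\bar w=f_i(\xi):=c_i(0)\xi+\gamma_i+h_i(\xi,1).
\]
In the plane, these curves are a cubic with a node at $o$, a conic through $o$, and $m-2$ lines. On $\FF_1$ we have
\begin{equation}\label{e:numbers}
G^2=-1,\qquad \overline C_i\cdot G=z_i,\qquad \overline C_i\cdot\overline C_j=1+z_i+z_j.
\end{equation}
The curve $G$ is crossed transversally by $\overline C_1$ at $\xi=\pm1$ and by $\overline C_2$ at $\xi=3$.

\begin{lem}\label{l:generic}
The $\gamma_i$ can be chosen so that the curves $\overline C_i$ meet only in transverse double points, which lie on distinct fibres, off $G$ and off the fibre $\tau=0$.
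\end{lem}

\begin{proof}
No two of the curves meet on $G$ or over $\tau=0$, whatever the constants are. Choose the $\gamma_j$ one after the other. For $i<j$, the points of $\overline C_i\cap\overline C_j$ are the solutions of $f_i-(f_j-\gamma_j)=\gamma_j$. The left side does not involve $\gamma_j$, and it is not constant because $c_i(0)\neq c_j(0)$. So for all but finitely many $\gamma_j$ the solutions are simple and avoid the $\xi$--coordinates of the intersection points among $\overline C_1,\dots,\overline C_{j-1}$. A common solution for two indices $i,i'<j$ would be such a coordinate, so there is none.
\end{proof}

Fix such constants. The intersections $\overline{\cC}_i\cap\overline{\cC}_j$ are then disjoint smooth curves, transverse to $\FF_1$ and disjoint from $\cG$. Let $T_0$ be the blow--up of $Y$ along them. The strict transforms $\cC_i$ of the $\overline{\cC}_i$ are disjoint sections. The surface $S_0\subset T_0$ over $e$ is the blow--up of $\FF_1$ at the double points. By \eqref{e:numbers}, the curves $C_i=\cC_i\cap S_0$ satisfy
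\[
C_i^2=1+2z_i-\sum_{j\neq i}(1+z_i+z_j)=-\beta_i.
\]
Note also that $\cO_{T_0}(-S_0)$ restricts to $\cO_{S_0}(F)$.

Finally, for each $i$ blow up $b_i-\beta_i$ curves of the form $\cC_i\cap\{\xi=\text{const}\}$, with general constants. Call the result $T$, and let $\cE$ be the sum of the exceptional divisors of $T\to T_0$. We keep the names $\cC_i$ and $\cG$ for the strict transforms. The divisor $\cC$ has degree $1$ or $2$ on each exceptional curve in a fibre, and degree at least $m-2$ on the remaining component of the fibre. So $T$ satisfies the three conditions of Theorem~\ref{t:family}, and we obtain a smoothing $\cX=\Spec A$ of $X$.

\begin{prop}\label{p:forms}
Let $M_n$ be the space of rational functions $f$ such that
\[
\operatorname{div}f+n(m-4)\cG+n\cE\geq0\quad\text{on }T^*.
\]
Then $\bigoplus_{n\geq0}H^0(\cX,\cO_\cX(2nK_\cX))\cong\bigoplus_{n\geq0}M_n$ as graded $A$--algebras.
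\end{prop}

\begin{proof}
Consider the bicanonical form
\[
\Theta=\frac{(dx\wedge dt\wedge dw)^{\otimes2}}{\ell_1\cdots\ell_m}.
\]
On $Y\setminus\FF_1$ the numerator has divisor $-4\cG$, and $\ell_i$ has divisor $\overline{\cC}_i-\cG$. Along each exceptional divisor of $T\to Y$ the numerator vanishes to order two. The denominator vanishes to order two along those of $T_0\to Y$, and to order one along $\cE$. Therefore $\operatorname{div}\Theta=(m-4)\cG+\cE$ on $T^*$. As $\cX\setminus T^*$ has codimension two, $f\mapsto f\Theta^n$ is the required isomorphism.
\end{proof}

Thus, apart from $\cE$, the canonical class is a positive multiple of $\cG$; this is where the bound $m\geq5$ is essential. We now add a combination of the curves of the cap to $G$ so as to reach the boundary of the ample cone. Put
\[
\kappa=\frac{1-4/\beta_1-1/\beta_2}{1+2/\beta_1+1/\beta_2},\qquad a_i=\frac{z_i+\kappa}{\beta_i},\qquad
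P=G+\kappa F+\sum_i a_iC_i .
\]
Since $\beta_1\geq8$ and $\beta_2\geq7$, we have $0<\kappa<1$. The definitions give
\begin{equation}\label{e:kappa}
\kappa+2a_1+a_2=1,\qquad (m-4)a_i<1 .
\end{equation}

\begin{lem}\label{l:P}
The $\mathbb Q$--divisor $P$ on $S_0$ is nef, and $P\cdot G=P\cdot C_i=0$ for all $i$. If $k>0$ is an integer such that $k\kappa$ and all $ka_i$ are integers, then the restriction of $\cO_{S_0}(kP)$ to $G\cup C_1$ is nontrivial.
\end{lem}

\begin{proof}
We have $P\cdot G=-1+\kappa+2a_1+a_2=0$, $P\cdot C_i=z_i+\kappa-a_i\beta_i=0$ and $P\cdot F>0$. So $P$ is effective and has nonnegative degree on each of its components. Hence it is nef.

Let $E_{ij}$ be the sum of the exceptional curves over $\overline C_i\cap\overline C_j$, and put $\mu_{ij}=k(a_i+a_j)>0$. The divisor $kP+\sum_{i<j}\mu_{ij}E_{ij}$ is pulled back from $\FF_1$ and has degree zero on $G$. Therefore
\[
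kP\sim dH-\sum_{i<j}\mu_{ij}E_{ij}
\]
for some integer $d$, where $H$ is a general line $\bar w=\lambda\xi+\lambda'$. The support of the right side misses $G$. A trivialization of the corresponding bundle on $G\cup C_1$ thus consists of a nonzero constant on $G$ and a rational function $\Pi$ on $C_1$ with divisor $(\sum_j\mu_{1j}E_{1j}-dH)|_{C_1}$. The two must agree at both points of $G\cap C_1$, so $\Pi(1)=\Pi(-1)$ in the coordinate $\xi$.

On the other hand we can write $\Pi$ down. With $\alpha_j=\alpha_j(\xi,1)$, the divisors $E_{1j}|_{C_1}$ and $H|_{C_1}$ are the zero sets of the polynomials
\[
Q_j=\alpha_1\alpha_j(f_1-f_j),\qquad Q_0=\alpha_1(f_1-\lambda\xi-\lambda').
\]
So $\Pi$ is a constant multiple of $Q_0^{-d}\prod_{j\geq2}Q_j^{\mu_{1j}}$. At $\xi=\pm1$ we have $\alpha_1=0$ and $\alpha_1f_1=1$. Hence $Q_0(\pm1)=1$ and $Q_j(\pm1)=1$ for $j\geq3$, while $Q_2(1)=-2$ and $Q_2(-1)=-4$. It follows that $\Pi(1)/\Pi(-1)=2^{-\mu_{12}}\neq1$, and no trivialization exists.
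\end{proof}

\begin{rem}
For $\Gamma(8,7,6,6,6)$ the surface $S_0$ is the plane blown up at $23$ points, and $\kappa=10/39$. The class of $P$ is a positive multiple of
\[
93H-27E_{12}-19\sum_{j\geq3}E_{1j}-13\sum_{j\geq3}E_{2j}-5\sum_{3\leq i<j}E_{ij}.
\]
\end{rem}

\section{The nonexistence of canonical models}\label{s:four}

We can now show that the smoothings of Section~\ref{s:three} violate Koll\'ar's conjecture.

\begin{thm}\label{t:main}
Suppose that $m\geq5$, $b_1\geq3m-7$, $b_2\geq2m-3$, and $b_i\geq m+1$ for $i\geq3$. Then every normal surface singularity with resolution graph $\Gamma(b_1,\dots,b_m)$ is rational of multiplicity $m$, and it has a one--parameter smoothing $(\cX,0)$ whose canonical algebra is not finitely generated. More precisely, there is no $N\geq1$ for which $\bigoplus_{n\geq0}\cO_{\cX}(nNK_\cX)_0$ is a finitely generated $\cO_{\cX,0}$--algebra, either algebraically or analytically.
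\end{thm}

The proof exhibits an infimum which finite generation would force to be a minimum. For $f\in M_n$ put $k=n(m-4)$, and regard $f$ as a rational section of $\cO_{T_0}(k\cG)$. This section is regular outside $S_0\cup\cC$, so it can be restricted to the smooth surface $\cG$. Let $\nu(f)$ be the order of the restriction along the curve $G\subset\cG$, with $\nu(f)=\infty$ if the restriction is zero. Then $\nu$ is additive on products, and $\nu(f+f')\geq\min\{\nu(f),\nu(f')\}$ when $f$ and $f'$ have the same degree.

\begin{prop}\label{p:approx}
For every $\kappa'>\kappa$ and every $N\geq1$ there are a positive multiple $n$ of $N$ and an element $f\in M_n$ with $\nu(f)<\kappa'n(m-4)$.
\end{prop}

\begin{proof}
The divisor $\sum C_i$ is relatively ample for $S_0\to e$, so $\sum C_i+lF$ is ample for some $l>0$. By \eqref{e:kappa} we can choose a rational $\epsilon>0$ with $\kappa+\epsilon l<\kappa'$ and $(m-4)(a_i+\epsilon)<1$ for all $i$. The $\mathbb Q$--divisor
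\[
\mathcal D=\cG-(\kappa+\epsilon l)S_0+\sum_i(a_i+\epsilon)\cC_i
\]
on $T_0$ restricts to $P+\epsilon(\sum C_i+lF)$ on $S_0$, which is ample by Lemma~\ref{l:P}. Now $S_0$ is the closed fibre of the proper morphism $T_0\to B$, and $B$ is local. Since ampleness on a fibre is an open condition \cite[Theorem~1.2.17]{Laz}, the divisor $\mathcal D$ is ample.

So if $n$ is sufficiently divisible and $k=n(m-4)$, then $\cO_{T_0}(k\mathcal D)$ has a section $f$ which does not vanish identically on $G$. As a function, $f$ has a pole of order at most $k(a_i+\epsilon)<n$ along $\cC_i$. Its poles along $\cE$ therefore have order less than $n$ as well. Hence $f\in M_n$, and $\nu(f)=k(\kappa+\epsilon l)<\kappa'k$.
\end{proof}

\begin{prop}\label{p:strict}
If $n\geq1$ and $f\in M_n$, then $\nu(f)>\kappa n(m-4)$.
\end{prop}

\begin{proof}
Put $k=n(m-4)$ and $j=\nu(f)$, and suppose that $j\leq\kappa k$. After replacing $f$ by a power we may assume that $k\kappa$ and all $ka_i$ are integers. We work on $T_0$.

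We first bound the poles of $f$ near the curve $C_i=S_0\cap\cC_i$, for $i=1,2$. On the complement of the other sections, consider the following sheaves of rational functions, where $d,r,p$ are integers:
\[
\cL(d,r)=\cO(k\cG-dS_0+r\cC_i),\qquad \cF_p=\sum_{d-\beta_ir\geq p}\cL(d,r).
\]
Let $s$ and $u$ be local equations of $S_0$ and $\cC_i$. They are part of a coordinate system along $C_i$, and $\cF_p$ is the filtration by weight in which $s$ has weight $1$ and $u$ has weight $\beta_i$. Expansion in $s$ and $u$ therefore shows that the natural map
\begin{equation}\label{e:graded}
\bigoplus_{d-\beta_ir=p}\cL(d,r)|_{C_i}\longrightarrow\cF_p/\cF_{p+1}
\end{equation}
is an isomorphism. Each summand has degree $kz_i+d-\beta_ir=kz_i+p$. So $\cF_p/\cF_{p+1}$ has no nonzero sections if $p<-kz_i$. Since $f$ is a section of some $\cF_p$, it is a section of $\cF_{-kz_i}$.

Let $q$ be a point of $G\cap C_i$, and let $g$ be a local equation of $\cG$ there. Then $(g,s,u)$ are coordinates at $q$, and we have shown that
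\begin{equation}\label{e:expand}
g^kf=\sum_{\beta_ir\leq d+kz_i}f_{d,r}(g)\,s^du^{-r}.
\end{equation}

Now restrict to $\cG$. The leading coefficient of the restriction along $G$ is a nonzero rational section $\phi$ of the bundle $\cO(k\cG-jS_0)|_G$, which has degree $j-k$. It is regular away from the two points of $G\cap C_1$ and the single point of $G\cap C_2$. At such a point it is given by $\sum_r f_{j,r}(0)u^{-r}$, so by \eqref{e:expand} its pole has order at most $(j+kz_i)/\beta_i$. Counting zeros and poles gives
\[
0\leq j-k+2\,\frac{j+2k}{\beta_1}+\frac{j+k}{\beta_2}.
\]
The right side is strictly increasing in $j$, and by \eqref{e:kappa} it vanishes at $j=\kappa k$. Hence $j=\kappa k$, and $\phi$ is a regular section over $G$ of
\[
\cL=\cO\Bigl(k\cG-k\kappa S_0+\sum_i ka_i\cC_i\Bigr).
\]
This bundle restricts to $\cO_{S_0}(kP)$ on $S_0$. It has degree zero on $G$, so $\phi$ vanishes nowhere.

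Finally take $i=1$ and $p=-2k$ in \eqref{e:graded}. The pair $(d,r)=(k\kappa,ka_1)$ satisfies $d-\beta_1r=-2k$, and the corresponding component of $f$ is a section $\psi$ of $\cL|_{C_1}$. At either point of $G\cap C_1$, use the local generator $g^{-k}s^{k\kappa}u^{-ka_1}$ of $\cL$. By \eqref{e:expand}, both $\phi$ and $\psi$ take the value $f_{k\kappa,ka_1}(0)$ there. In particular $\psi\neq0$, and since $\cL$ has degree zero on $C_1$, the section $\psi$ vanishes nowhere. Thus $\phi$ and $\psi$ glue to a trivialization of $\cO_{S_0}(kP)$ on $G\cup C_1$. This contradicts Lemma~\ref{l:P}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Rationality and the multiplicity were established in Section~\ref{s:two}. Let $\cX$ be the smoothing of Section~\ref{s:three}, and suppose that the algebra in the statement is finitely generated for some $N$. The analytic local ring is faithfully flat over $A_\fm$, and the analytic algebra is obtained from the algebraic one by this extension of scalars. So it is enough to treat the algebraic case.

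Passing to a Veronese subalgebra and using Proposition~\ref{p:forms}, we find that $\bigoplus_{N\mid n}(M_n)_\fm$ is generated over $A_\fm$ by finitely many elements $g_l\in M_{n_l}$ with $n_l>0$. The generators $x,t,y_i$ of $\fm$ vanish along $S$. Hence $\nu\geq0$ on $A$, $\nu>0$ on $\fm$, and $\nu=0$ on $A\setminus\fm$. So $\nu$ extends to the localizations, and it is nonnegative on $A_\fm$.

By Proposition~\ref{p:strict} there is a $\kappa'>\kappa$ such that $\nu(g_l)\geq\kappa'n_l(m-4)$ for every $l$. Then $\nu(f)\geq\kappa'n(m-4)$ for every $f\in M_n$ with $N\mid n$. This contradicts Proposition~\ref{p:approx}.
\end{proof}

We close with the consequence for the base $\Def(X)$ of the miniversal deformation. A P--modification of $X$ is a proper modification $U\to X$, not necessarily normal, which has $H^1(U,\cO_U)=0$ and admits a $\mathbb Q$--Gorenstein smoothing with relatively ample canonical class \cite{Kol,Stbook}. Take an irreducible family of such smoothings, normalize its base and its total space, and blow it down. This gives a normal germ $\Lambda$, a map $\Lambda\to\Def(X)$ inducing a deformation $\cX_\Lambda$ of $X$, and a projective modification $\rho\colon\cU\to\cX_\Lambda$ with $\cU$ normal. We need only the following two properties.
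\begin{enumerate}
\item[(a)] The map $\rho$ is an isomorphism on the general fibre over $\Lambda$, and its exceptional set has dimension at most one in every fibre.
\item[(b)] The divisor $K_{\cU/\Lambda}$ is $\mathbb Q$--Cartier and $\rho$--ample.
\end{enumerate}
A component $W$ of $\Def(X)$ \emph{comes from a P--modification} if it is the image of such a germ $\Lambda$, so that every neighbourhood of the base point of $\Lambda$ maps onto a neighbourhood of the origin in $W$.

\begin{cor}\label{c:comp}
Every singularity as in Theorem~\ref{t:main} has a smoothing component which does not come from a P--modification.
\end{cor}

\begin{proof}
The smoothing $\cX$ is induced by an arc $\Delta\to\Def(X)$. Let $W$ be a component containing this arc, and suppose that $W$ is the image of $\Lambda$ as above. Then $\Lambda\times_W\Delta$ has points with $t\neq0$ arbitrarily close to its base point, so it contains a curve germ on which $t$ is not constant. Thus the arc lifts to $\Lambda$ after a finite base change $\Delta'\to\Delta$. Put $\cX'=\cX\times_\Delta\Delta'$. This threefold is normal, since its fibres over $\Delta'$ are.

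By (a), $\rho$ has no exceptional divisor. Over the locus where $\cX_\Lambda\to\Lambda$ is smooth we therefore have $K_{\cU/\Lambda}=\rho^*K_{\cX_\Lambda/\Lambda}$. By (b), $\rho$ is finite over this locus, and hence an isomorphism there. Now pull $\rho$ back to $\Delta'$ and normalize the component dominating $\cX'$. We obtain a projective modification of $\cX'$ which is an isomorphism away from the origin, and whose fibre over the origin has dimension at most one. For some $N\geq1$ it carries a relatively ample line bundle extending $\cO(NK_{\cX'/\Delta'})$. The section algebra of this bundle is finitely generated, and it equals $\bigoplus_n\cO_{\cX'}(nNK_{\cX'/\Delta'})$.

The map $\cX'\to\cX$ is finite and faithfully flat, and the last algebra is the pullback of $\bigoplus_n\cO_\cX(nNK_{\cX/\Delta})$. So this algebra is finitely generated too, contrary to Theorem~\ref{t:main}.
\end{proof}

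\begin{thebibliography}{99}

\bibitem{Art} M. Artin, \emph{On isolated rational singularities of surfaces}, Amer. J. Math. \textbf{88} (1966), 129--136.

\bibitem{Cut} S. D. Cutkosky, \emph{Weil divisors and symbolic algebras}, Duke Math. J. \textbf{57} (1988), 175--183.

\bibitem{Eli} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. \textbf{8} (2004), 277--293.

\bibitem{GS} D. T. Gay and A. I. Stipsicz, \emph{On symplectic caps}, in: Perspectives in Analysis, Geometry, and Topology, Progr. Math. \textbf{296}, Birkh\"auser, 2012.

\bibitem{JS} J. Jeon and D. Shin, \emph{Deformations of weighted homogeneous surface singularities with big central node}, preprint, 2023.

\bibitem{dJvS} T. de Jong and D. van Straten, \emph{Deformation theory of sandwiched singularities}, Duke Math. J. \textbf{95} (1998), 451--522.

\bibitem{Kol} J. Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry \textbf{1} (1991), 113--199.

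\bibitem{Kol2} J. Koll\'ar, \emph{Two examples of surfaces with normal crossing singularities}, Sci. China Math. \textbf{54} (2011), 1707--1712.

\bibitem{KSB} J. Koll\'ar and N. I. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. \textbf{91} (1988), 299--338.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{NP} A. N\'emethi and P. Popescu-Pampu, \emph{On the Milnor fibers of sandwiched singularities}, Int. Math. Res. Not. (2010), 1041--1061.

\bibitem{PS} H. Park and D. Shin, \emph{Deformations of sandwiched surface singularities and the minimal model program}, preprint, 2022.

\bibitem{Pin} H. Pinkham, \emph{Deformations of normal surface singularities with $\C^*$ action}, Math. Ann. \textbf{232} (1978), 65--84.

\bibitem{Spi} M. Spivakovsky, \emph{Sandwiched singularities and desingularization of surfaces by normalized Nash transformations}, Ann. of Math. \textbf{131} (1990), 411--491.

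\bibitem{St} J. Stevens, \emph{Partial resolutions of rational quadruple points}, Internat. J. Math. \textbf{2} (1991), 205--221.

\bibitem{Stbook} J. Stevens, \emph{Deformations of Singularities}, Lecture Notes in Math. \textbf{1811}, Springer, 2003.

\bibitem{Zar} O. Zariski, \emph{The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. \textbf{76} (1962), 560--615.

\end{thebibliography}

\end{document}
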